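# Kolyvagin's conjecture for Heegner cycles at almost all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a non-CM newform of even weight $k\ge4$ on $\Gamma_0(N)$. We prove that, for $\mathfrak p$ outside an explicit finite set depending only on $f$, the system of Kolyvagin classes built from Heegner cycles is non-zero modulo $\mathfrak p$. This holds over every imaginary quadratic field of discriminant less than $-4$ that satisfies the Heegner hypothesis and is unramified at $p$. The level is arbitrary, $f$ may be ordinary or not, and $p$ may be split or inert. For these primes this establishes a strong form of a conjecture of Masoero. As an application we compute the exact order of the Shafarevich–Tate group in terms of the basic Heegner cycle.

## 1. Introduction

By applying derivative operators to Heegner points, Kolyvagin attached to an elliptic curve a system of Galois cohomology classes. He conjectured that this system is never zero, and showed that it then governs the Selmer group in every rank [Kol]. W. Zhang proved the conjecture for a large class of curves and primes [Zh]. For later work in weight two, see [Sw], [BCGS], [CS] and [LZ].

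This paper concerns the same problem in higher weight. Let $f\in S_k(\Gamma_0(N))$ be a non-CM newform of weight $k=2r\ge4$ and level $N\ge1$. Fix a prime $\mathfrak p\mid p$ of its coefficient field, with completed ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$. Let $V$ be the self-dual twist of the $\mathfrak p$-adic representation of $f$, let $T\subset V$ be a stable lattice, and put $W=V/T$ and $\bar T=T/\varpi T$. We write $\bar\rho$ for the representation on $\bar T$, and $\mathrm{ad}$ for the trace zero endomorphisms of $\bar T$.

Let $K$ be an imaginary quadratic field of discriminant $-D<-4$ in which the primes dividing $N$ split. Heegner cycles on Kuga–Sato varieties give a class $y_K\in H^1_f(K,T)$. They also give derived classes $\kappa_j(m)\in H^1(K,T/\varpi^j)$, where $m$ is a square-free product of inert primes $\ell$ with $\ell+1\equiv a_\ell(f)\equiv0 \pmod{\varpi^j}$. The Shafarevich–Tate group $\text{Ш}(K,W)$ is the quotient of $H^1_f(K,W)$ by the part coming from algebraic cycles.

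**Theorem 1.1 (Nekovář [Ne1]).** *If $y_K\ne0$, then $H^1_f(K,W)$ has corank one and $\text{Ш}(K,W)$ is finite.*

Masoero [Mas] described these groups in terms of the divisibility of the classes $\kappa_j(m)$. His work leaves two questions open. The description of the Selmer group assumes that some $\kappa_j(m)$ is non-zero, which is [Mas, Conjecture 1]. The formula for the order of $\text{Ш}(K,W)$ contains an unknown term, the largest power of $\varpi$ dividing all the classes. We answer both questions under the following assumptions.

- **(A1)** $p\nmid N$ and $p>k+1$.
- **(A2)** The image of $\bar\rho$ contains a conjugate of $\mathrm{SL}_2(\mathbb F_p)$.
- **(A3)** $H^0(\mathbb Q_\ell,\mathrm{ad}(1))=0$ for every $\ell\mid N$.

These do not involve $K$, and by [Ri] and [We] they exclude only finitely many $\mathfrak p$.

**Theorem 1.2.** *Assume (A1)–(A3) and $p\nmid D$. Then for every $j\ge1$ there is an $m$ such that $\kappa_j(m)$ is non-zero modulo $\varpi$.*

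**Theorem 1.3.** *Under the same assumptions, $y_K\ne0$ if and only if $H^1_f(K,W)$ has corank one. In that case*
$$\operatorname{length}_{\mathcal O}\text{Ш}(K,W)=2\operatorname{length}_{\mathcal O}\bigl(H^1_f(K,T)/\mathcal Oy_K\bigr).$$

For Ramanujan's form $\Delta$, for example, the theorems apply to all $p\ge17$ other than $23$ and $691$, and to every $K$ as above that is unramified at $p$.

Cases of Theorem 1.2 were proved by Longo–Vigni [LV], Wang [Wa] and Longo–Pati–Vigni [LPV], and at non-ordinary primes by Da Ronche [DR]. These works build on Zhang's method, which needs the Tamagawa number formula in rank zero for a congruent form and for its twist by $K$. They inherit ramification hypotheses at primes dividing $N$ exactly. To our knowledge none of them covers level one, or a level with no simple prime factor. The recent non-ordinary formula of [CLW] is stated for square-free level, which the twist does not have.

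Our proof uses no rank zero formula, and has two parts.

First we treat a well-chosen auxiliary field $K_0$. We show that Taylor–Wiles deformations of $\bar\rho$ contain a newform of Selmer rank one over $K_0$, however large the rank of $f$ may be (§6). For that form, an Iwasawa-theoretic divisibility forces the Kolyvagin system to be non-zero modulo $\varpi$, and this passes to $f$ (§7). The idea of deforming to rank one comes from [BCGS], where one twists by anticyclotomic characters. Deforming the form itself is what frees us from any ordinarity assumption.

Then we pass from $K_0$ to $K$. By level raising in the style of [BD] and [Zh], the conjecture becomes the statement that a toric period of a definite quaternionic form is a unit (§5). We arrange for one form to serve both fields, and compare its periods by Waldspurger's formula (§8).

The divisibility used in §7 is an Eisenstein congruence theorem from the preprint of Fouquet and Wan [FW], stated as Theorem 7.1(1). We do not treat the finitely many primes allowed in [Mas] at which (A1) or (A3) fails. When (A3) fails, Tamagawa factors are expected to make the statement modulo $\varpi$ false in general.

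**Notation and conventions.** We write $\eta_K$ for the quadratic character of $K$, and $K[n]$ for the ring class field of conductor $n$. Superscripts $\pm$ denote eigenspaces for complex conjugation, and $x_v$ is the localization of a class $x$ at $v$. Frobenius elements are arithmetic. The Hecke operator $T_\ell$ is normalized to have eigenvalue $\ell^{1-r}a_\ell(f)$, the trace of Frobenius on $V$. Extending $\mathcal O$ does not affect our statements, and we do so when convenient.

## 2. Galois representations and Selmer groups

In this section we collect the Galois-theoretic tools. Assumptions (A1)–(A3) are in force throughout, so that $p\ge7$.

### 2.1. The residual representation

**Lemma 2.1.** *(1) The inertia group at $p$ fixes no non-zero vector of $\bar T$.*

*(2) Let $\ell\mid N$. Every lift of $\bar\rho|_{G_{\mathbb Q_\ell}}$ with cyclotomic determinant is minimally ramified, and so has the same conductor as $\bar\rho$. Moreover $H^0(\mathbb Q_\ell,\bar T)=0$.*

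*Proof.* The Hodge–Tate weights of $V$ are $r$ and $1-r$, with $2\le r\le(p-3)/2$. So (1) follows from Fontaine–Laffaille theory.

By (A3) and local duality, the local lifting ring at $\ell$ is smooth. Its minimally ramified quotient is smooth of the same dimension [CHT, §2.4.4], so the two coincide. If $\ell^2\mid N$, then $V^{I_\ell}=0$, hence $\bar T^{I_\ell}=0$. If $\ell\,\|\,N$, then Frobenius acts by $\pm\ell$ on the line $\bar T^{I_\ell}$ and by $\ell^2$ on the line $\mathrm{ad}(1)^{I_\ell}$. By (A3) we have $\ell^2\not\equiv1\pmod p$, which proves (2). ∎

We often use the following consequence of local duality: if $v\nmid p$ and a quadratic twist of $\bar T$ has no local invariants at $v$, then all its local cohomology vanishes.

By Dickson's theorem we may suppose that the image of $\bar\rho$ lies between $\mathrm{SL}_2(\mathbb F')$ and $\bar{\mathbb F}^\times\mathrm{GL}_2(\mathbb F')$ for a finite field $\mathbb F'$. Its determinant is $\mathbb F_p^\times$, so the square of each of its elements lies in $\mathrm{GL}_2(\mathbb F')$. It therefore contains every matrix in $\mathrm{GL}_2(\mathbb F_p)$ with square determinant.

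**Lemma 2.2.** *Let $L$ be the compositum of $\mathbb Q(\bar T)$ with a finite abelian extension of $\mathbb Q$. Let $A_1,\dots,A_n$ be distinct modules among $\mathrm{ad}$, $\mathrm{ad}(1)$ and the twists $\bar T\otimes\theta$, where $\theta$ is a character of $\mathrm{Gal}(L/\mathbb Q)$ with $\theta^2=1$ and conductor prime to $Np$. Let $S_i\subset H^1(\mathbb Q,A_i)$ be finite-dimensional. Then the image of*
$$G_L\longrightarrow\prod_i\mathrm{Hom}(S_i,A_i)$$
*is the product of its projections, and the $i$-th projection spans $\mathrm{Hom}(S_i,A_i)$ over $\mathbb F$.*

*Proof.* The normal subgroup $\mathrm{SL}_2(\mathbb F')$ of $\mathrm{Gal}(L/\mathbb Q)$ has $H^0=H^1=0$ on each $A_i$; for $\mathrm{ad}$, see [DDT, Lemma 2.48]. So restriction to $G_L$ is injective, and the spanning statement follows from absolute irreducibility. The scalars $-1$ and $2$, and the elements of $\mathrm{Gal}(L/\mathbb Q(\bar T))$, give central elements that act on each $A_i$ through $\mathbb F_p^\times$ and distinguish the $A_i$. Hence the factors have no common constituent over $\mathbb F_p$. ∎

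### 2.2. Selmer groups

A *Heegner pair* $(K,\chi)$ consists of an imaginary quadratic field $K$ of discriminant less than $-4$, unramified at $p$, and a Dirichlet character $\chi$ with $\chi^2=1$. We require that the conductor $c$ of $\chi$ be prime to $Np$, that all primes dividing $Nc$ split in $K$, and that $\chi(\ell)=1$ for $\ell\mid N$.

At $p$ we use the local condition on $T/\varpi^j$ induced from $H^1_f$. It consists of the Fontaine–Laffaille extension classes [BK, §4]. It is self-dual, it is compatible with the inclusions and projections between the modules $T/\varpi^j$, and it can be tested over any unramified extension. Elsewhere we use the unramified condition, except at two kinds of auxiliary primes.

A prime $q\nmid Np$ is *admissible of sign* $\pm$ if $\bar\rho(\mathrm{Frob}_q)$ has eigenvalues $\pm1,\pm4$. Then $q\equiv4\not\equiv\pm1\pmod p$. If the sign is $-$, then $H^1(\mathbb Q_q,\bar T)=0$. If it is $+$, this group is a hyperbolic plane. Its two isotropic lines are the unramified line and the *ordinary* line $H^1(\mathbb Q_q,\mathbb F(1))$.

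A *Kolyvagin prime of depth $j$* is a prime $\ell\nmid Np$, inert in $K$, with $\ell+1\equiv a_\ell(f)\equiv0\pmod{\varpi^j}$. The group $H^1(K_\ell,T/\varpi^j\otimes\chi)$ is then the direct sum of its unramified part and its *transverse* part, which consists of the classes that split over $K[\ell]$. Each of its two eigenspaces is a hyperbolic plane over $\mathcal O/\varpi^j$, spanned by an unramified line and a transverse line.

Let $Q$ be a square-free product of admissible primes inert in $K$, and $m$ a square-free product of Kolyvagin primes of depth $j$. We write
$$\mathrm{Sel}_{Q,j}(m)\subset H^1(K,T/\varpi^j\otimes\chi)$$
for the Selmer group that is ordinary at $Q$ and transverse at $m$. We omit $j$ when $j=1$. Similarly, $S_Q(\theta)\subset H^1(\mathbb Q,\bar T\otimes\theta)$ is the Selmer group over $\mathbb Q$ that is ordinary at $Q$. Then
$$\mathrm{Sel}_Q(1)=S_Q(\chi)\oplus S_Q(\chi\eta_K).$$

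Let $\epsilon$ be the root number of $f$. For $\theta\in\{\chi,\chi\eta_K\}$ the root number of $f\otimes\theta$ is $\epsilon\,\theta(-1)$. The parity theorem [Ne2, Theorem B] and Flach's alternating pairing [Fl] give
$$(-1)^{\dim S_1(\theta)}=\epsilon\,\theta(-1).\tag{2.1}$$

If a self-dual Selmer structure is relaxed at one prime, the image of the relaxed Selmer group in the local cohomology is its own orthogonal complement. This has the following consequence.

**Lemma 2.3.** *Let $q\nmid Q$ be admissible, with $\theta$ unramified at $q$. If $\theta(q)$ is not the sign of $q$, then $S_{Qq}(\theta)=S_Q(\theta)$. Otherwise, passing from $Q$ to $Qq$ lowers the dimension by one if $S_Q(\theta)$ localizes non-trivially at $q$, and raises it by one if not.* ∎

### 2.3. Deformation conditions

All deformations of $\bar\rho$ will have cyclotomic determinant, be Fontaine–Laffaille at $p$, and be unrestricted at the primes dividing $N$. A deformation is *special* at an admissible prime $q$ if locally it is an extension of $\delta$ by $\delta(1)$. Here $\delta$ is the unramified character whose value on Frobenius is the sign of $q$.

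These local conditions are smooth ([Ram], [DFG], and (A3)). The tangent space has dimension $\dim H^0(\mathbb Q_v,\mathrm{ad})$ for $v\ne p$, and one more for $v=p$. At $q$ it is the line $H^1(\mathbb Q_q,\mathbb F(1))$, which meets the unramified line trivially.

## 3. Heegner cycles and Kolyvagin classes

In this section we define Kolyvagin classes on Shimura curves, together with their analogues on definite quaternion algebras.

### 3.1. CM cycles

Put $\mathcal L=\mathrm{Sym}^{k-2}(\mathcal O^2)\otimes\det^{1-r}$, a self-dual representation of $\mathrm{PGL}_2(\mathbb Z_p)$. We use the same letter for the associated local systems. Let $Q$ be a square-free product of admissible primes, called *even* or *odd* according to the number of its prime factors. Take an Eichler order of level $N$ in the quaternion algebra of discriminant $Q$. Let $\mathfrak m$ be the maximal ideal attached to $\bar\rho$ in the algebra of Hecke operators away from $NQp$.

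For even $Q$, let $X_Q$ be the Shimura curve, with $X_1=Y_0(N)$, and put
$$H_Q=H^1\bigl(X_{Q,\bar{\mathbb Q}},\mathcal L(1)\bigr)_{\mathfrak m}.$$
For odd $Q$, let $M_Q$ be the localization at $\mathfrak m$ of the module of divisors with coefficients in $\mathcal L$ on the corresponding finite Shimura set. All stabilizers have order prime to $p$. They can be removed by adding an auxiliary level structure of degree prime to $p$ and taking invariants.

Since $\bar\rho$ is irreducible, $H_Q$ is free over $\mathcal O$, the geometric cohomology in other degrees vanishes at $\mathfrak m$, and cusps play no role. We use Ihara's lemma [DT]. It says that, for $q\nmid NQp$, the two degeneracy maps from level $N$ to level $Nq$ are jointly injective on cohomology with coefficients in $\mathcal L/\varpi$, localized at $\mathfrak m$. This holds for both parities of $Q$.

Let $(K,\chi)$ be a Heegner pair in which the primes dividing $Q$ are inert. Choose a CM point of conductor one. Its standard Hecke translates are CM points $x_n$ of every conductor $n$ prime to $NQp$. We call this a *CM family*.

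At $p$, a square root of the discriminant of $K$ is a trace zero matrix. Its $(r-1)$-th symmetric power is a vector $v\in\mathcal L$ fixed by the torus. The group $\mathrm{Gal}(K[n]/K)$ acts on the pairs $z_n=(x_n,v)$. For odd $Q$ these pairs lie in $M_Q$. For even $Q$ their cycle classes are elements
$$y_n\in H^2\bigl(X_{Q,K[n]},\mathcal L(1)\bigr)_{\mathfrak m}=H^1(K[n],H_Q),$$
which are crystalline at $p$ and unramified outside $NQp$. For $Q=1$ they are, up to units, the Abel–Jacobi images of Nekovář's cycles; for general $Q$ see [Chi], [Wa]. If $\ell\nmid n$ is inert, then $\mathrm{cores}\,y_{n\ell}=T_\ell y_n$, and $z_{n\ell}\equiv\mathrm{Frob}_\ell z_n$ modulo the primes above $\ell$.

### 3.2. Kolyvagin classes

For a Kolyvagin prime $\ell$, fix a generator $\sigma_\ell$ of $\mathrm{Gal}(K[c\ell]/K[c])$ and put $D_\ell=\sum_{i=1}^{\ell}i\sigma_\ell^i$. Set
$$\mathbf D_m=\sum_s\chi(s)\,s\prod_{\ell\mid m}D_\ell,$$
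where $s$ runs over fixed lifts of the elements of $\mathrm{Gal}(K[c]/K)$.

Let $Q$ be even, and let $\xi:H_Q\to T/\varpi^j$ be equivariant for the Galois and Hecke actions. Since $\bar T$ has no invariants over $K[cm]$, there is a unique class
$$\kappa_\xi(m)\in H^1(K,T/\varpi^j\otimes\chi)\quad\text{restricting to}\quad\xi(\mathbf D_my_{cm}).$$
For odd $Q$ and a functional $\phi:M_Q/\mathfrak m\to\mathbb F$, put $\lambda_\phi(m)=\phi(\mathbf D_mz_{cm})$.

For $Q=1$ we take for $\xi$ the reduction of the surjection $H_1\to T$ attached to $f$. The resulting classes are denoted by $\kappa_j(m)$, and the system $\{\kappa_1(m)\}_m$ by $\bar\kappa(K,\chi)$. For $\chi=1$ these are the classes of the introduction, and $y_K$ is the image of the trace of $y_1$.

**Proposition 3.1.** *Suppose that $Q=1$ or $j=1$. Then $\kappa_\xi(m)\in\mathrm{Sel}_{Q,j}(m)$. For $\ell\nmid m$ we have*
$$\kappa_\xi(m\ell)_\ell=\psi_\ell\bigl(\kappa_\xi(m)_\ell\bigr),\tag{3.1}$$
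*where $\psi_\ell$ is an isomorphism from the unramified part to the transverse part that interchanges the two eigenspaces.*

*Proof.* The conditions outside $Qm$ follow from §2, since the local cohomology vanishes at the primes dividing $Nc$. The condition at $Q$ will be checked in the proof of Proposition 5.2. At $\ell\mid m$, the operator $D_\ell$ acts on unramified local classes as $\ell(\ell+1)/2\equiv0$, so the class is transverse.

For (3.1), let $F=\mathrm{Frob}_\ell$. Let $y$ and $x$ be the values at $F^2$ of cocycles representing $\mathbf D_my_{cm\ell}$ and $\mathbf D_my_{cm}$. The cocycle computation of [Ne1, §9] gives $\kappa_\xi(m\ell)(\sigma_\ell)=\pm\xi(a)$, where $a\in H_Q$ satisfies
$$(F^2-1)a=(\ell+1)y-T_\ell x.$$
The congruence relation gives $y\equiv Fx \pmod{(F^2-1)H_Q}$. The Eichler–Shimura relation gives $(\ell+1)F-T_\ell=\ell F^{-1}(F^2-1)$. By purity $F^2-1$ is injective, so $a\equiv\ell F^{-1}x\pmod{\ell+1}$. This proves (3.1). The eigenspaces are interchanged because complex conjugation inverts $\sigma_\ell$. ∎

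## 4. Consequences of global duality

We now study systems of classes satisfying Proposition 3.1. The arguments are variants of Kolyvagin's exchange of primes; compare [Kol], [How] and [Zh].

### 4.1. Classes modulo $\varpi$

We use the standard fact [How, Lemma 1.6.2] that two non-zero classes in opposite eigenspaces of $H^1(K,\bar T\otimes\chi)$ are simultaneously non-zero at infinitely many Kolyvagin primes of any given depth.

**Proposition 4.1.** *Let $j=1$, and suppose that the classes $\kappa(m)=\kappa_\xi(m)$ are not all zero.*

1. *For every admissible prime $q$ inert in $K$, whether or not it divides $Q$, some $\kappa(m)_q$ is non-zero.*
2. *For every depth, $\kappa(m)\ne0$ for some $m$ all of whose prime factors have that depth.*
3. *If $\dim\mathrm{Sel}_Q(m_0)=1$, then $\kappa(m_0)\ne0$.*

*Proof.* Let $\nu(m)$ be the number of prime factors of $m$. For either choice of sign, the projections of the classes $\kappa(m)$ to the eigenspaces $\pm(-1)^{\nu(m)}$ again satisfy Proposition 3.1. So we may assume that the $\kappa(m)$ are eigenvectors whose signs alternate with $\nu(m)$. We claim the following.

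$(*)$ *Suppose $\kappa(m)\ne0$ has sign $e$. Let $w$ be a Kolyvagin prime or an inert admissible prime with $H^1(K_w,\bar T\otimes\chi)^{-e}\ne0$. Then $\kappa(m\ell)_w\ne0$ for infinitely many $\ell$ of any given depth.*

Indeed, relax the condition at $w$ in $\mathrm{Sel}_Q(m)$. By duality the relaxed group contains a class $u\ne0$ of sign $-e$. Choose $\ell\nmid mw$ with $u_\ell\ne0$ and $\kappa(m)_\ell\ne0$. By (3.1), the local pairing of $u$ with $\kappa(m\ell)$ at $\ell$ is non-zero. The local pairings away from $\ell$ and $w$ vanish. By reciprocity the pairing at $w$ is non-zero, which proves $(*)$.

By (3.1) there are non-zero classes of both signs, so $(*)$ gives (1).

For a Kolyvagin prime $w$, let $m\star w$ denote $mw$ or $m/w$, whichever is a square-free integer. By (3.1), $\kappa(m)_w=0$ if and only if $\kappa(m\star w)_w=0$. Thus $(*)$ gives $\kappa((m\star w)\ell)_w\ne0$. Taking $w\mid m$, we can replace the prime factors of $m$ one at a time. This gives (2).

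For (3), choose $m$ with $\kappa(m)\ne0$ that differs from $m_0$ in as few primes as possible, and suppose $m\ne m_0$. By minimality, $\kappa(m)_w=0$ at every prime $w$ in which they differ. Hence $\kappa(m)\in\mathrm{Sel}_Q(m_0)$. Fix such a $w$, and choose $\ell\nmid mm_0$ so that $m'=(m\star w)\ell$ has $\kappa(m')_w\ne0$. Then $m'$ is also minimal, so $\kappa(m')\in\mathrm{Sel}_Q(m_0)$. Localization at $w$ shows that the two classes are independent, a contradiction. ∎

### 4.2. The order of the Shafarevich–Tate group

Take $Q=1$ and $\chi=1$, and suppose that $H^1_f(K,W)$ has corank one. Let $b$ be the length of its quotient by the maximal divisible subgroup. Let $\mu\le\infty$ be the length of $H^1_f(K,T)/\mathcal Oy_K$.

**Proposition 4.2.** *We have $2\mu\ge b$, with equality if and only if $\bar\kappa(K,1)\ne0$.*

*Proof.* Fix $J>3b$, put $R=\mathcal O/\varpi^J$, and write $S(m)=\mathrm{Sel}_{1,J}(m)$. By [How, Theorem 1.4.2], each $S(m)$ has the form $R^\varepsilon\oplus C\oplus C$ with $\varepsilon\in\{0,1\}$. Call $m$ *good* if $S(m)\simeq R\oplus N(m)$ with $\operatorname{length}N(m)\le b$. Then $1$ is good, and $\operatorname{length}N(1)=b$. For good $m$ put
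$$w(m)=\min\{J-\operatorname{length}R\kappa_J(m),\ J-b\}.$$
If $x$ generates the free summand and $\kappa_J(m)\in ax+N(m)$, then $w(m)=\min\{\operatorname{ord}_\varpi a,\,J-b\}$.

Let $m$ be good, and choose $x$ to be an eigenvector, of sign $e$. Let $u\in S(m)^{-e}$ have maximal order $\varpi^n$. Choose $\ell$ of depth $J$ such that localization at $\ell$ is injective on $Rx$ and on $Ru$.

In a hyperbolic plane over $R$, the submodules equal to their orthogonal complements are the $\varpi^aR\oplus\varpi^{J-a}R$. Apply this to each eigenspace of the Selmer group relaxed at $\ell$. We find that $S(m\ell)^e$ is the kernel of localization on $S(m)^e$. We also find that $S(m\ell)^{-e}$ localizes onto $\varpi^nR$, with the same kernel as $S(m)^{-e}$.

Hence $\operatorname{length}S(m\ell)=\operatorname{length}S(m)-2n$, and $S(m\ell)^{-e}$ has an element of order at least $\varpi^{J-n}$. Since $J>3b$, the integer $m\ell$ is good, with free summand of sign $-e$. A generator of this summand localizes to $\varpi^n$ times a unit. Modules of length at most $b$ localize into $\varpi^{J-b}R$. So (3.1) gives
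$$w(m)=\min\{w(m\ell)+n,\ J-b\}.$$

If $n=0$ but $N(m)\ne0$, then the next step has $n>0$. So after finitely many steps we reach an $m$ with $S(m)\simeq R$, and then
$$\min\{\mu,J-b\}=\min\{w(m)+b/2,\ J-b\}.$$
Thus $\mu\ge b/2$. Equality holds exactly when $w(m)=0$, that is, when $\kappa_1(m)\ne0$. As $\mathrm{Sel}_1(m)=S(m)[\varpi]$ has dimension one, Proposition 4.1(3) completes the proof. ∎

**Remark 4.3.** For $Q=1$, assumption (A3) was used only through the vanishing of $H^0(K_v,\bar T)$ at the primes $v$ dividing the level. The Heegner hypothesis was used only for this and for the existence of CM families. We will apply Proposition 4.2 to another newform in that generality.

## 5. Level raising

In this section we express the non-vanishing of $\bar\kappa(K,\chi)$ through one toric period. The two reciprocity laws below are due to Bertolini and Darmon [BD] in weight two; see [Chi] and [Wa] for higher weight. We give proofs because we need them without ramification or multiplicity one hypotheses.

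### 5.1. Reciprocity laws

**Proposition 5.1.** *Let $Q$ be even, let $\xi:H_Q\to\bar T$ be a non-zero equivariant map, and let $q\nmid Q$ be admissible. There is a non-zero $\phi:M_{Qq}/\mathfrak m\to\mathbb F$ with the following property. For every Heegner pair inert at $Qq$, every CM family on $X_Q$ and every $m$,*
$$\kappa_\xi(m)_q\ne0\iff\lambda_\phi(m)\ne0,$$
*where $\lambda_\phi$ is formed with the reduction of the family modulo $q$.*

*Proof.* Let $X$ be the fibre of $X_Q$ over $\mathbb F_{q^2}$. Its supersingular points are rational and form the Shimura set of discriminant $Qq$. Let $\phi$ be the composite of the cycle map with $\xi$:
$$M_{Qq}\longrightarrow H^1(\mathbb F_{q^2},H_Q)\longrightarrow H^1(\mathbb F_{q^2},\bar T)\simeq\mathbb F.$$
The equivalence holds because cycle classes commute with reduction, and the prime of $K$ above $q$ splits completely in $K[cm]$.

It remains to see that the first map is surjective. We follow Ihara and Ribet. By duality, we must show that an $\mathcal L/\varpi$-torsor $P$ on $X$ is trivial if its class lies in the $\mathfrak m$-part and it splits at all supersingular points.

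Let $\mathrm{Fr}$ be the $q$-power Frobenius of $X$. The canonical isomorphism $(\mathrm{Fr}^2)^*P\simeq P$ is then the identity on the supersingular fibres. The special fibre of the curve of level $Nq$ consists of two copies of $X$ glued along supersingular points. Its degeneracy maps are $\alpha=(1,\mathrm{Fr})$ and $\beta=(\mathrm{Fr},1)$. So $\alpha^*P$ and $\beta^*\mathrm{Fr}^*P$ are isomorphic on both copies, compatibly with the gluing.

Specialization gives the same relation on the generic fibre. By Ihara's lemma $P$ is geometrically trivial. Since the geometric $H^0$ vanishes at $\mathfrak m$, it is trivial. ∎

**Proposition 5.2.** *Let $Q$ be odd, let $\phi:M_Q/\mathfrak m\to\mathbb F$ be non-zero, and let $q\nmid Q$ be admissible. There is a non-zero equivariant map $\xi:H_{Qq}\to\bar T$ with the following property. For every Heegner pair inert at $Qq$ and every CM family of discriminant $Q$, there is a CM family on $X_{Qq}$ such that, for all $m$,*
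$$\kappa_\xi(m)_q\ne0\iff\lambda_\phi(m)\ne0.$$

*Proof.* Put $H=H_{Qq}$, and work over the unramified quadratic extension $K_q$ of $\mathbb Q_q$. Consider the Čerednik–Drinfeld model $\mathcal X$ of $X_{Qq}$. The chain complex of its dual graph, with coefficients in $\mathcal L$ and localized at $\mathfrak m$, is
$$\partial:E\longrightarrow U=M_Q\oplus M_Q.$$
Here $E$ is the analogue of $M_Q$ at level $Nq$. By Ihara's lemma $\partial$ is surjective, and
$$\partial\partial^*=\begin{pmatrix}q+1&-T_q\\-T_q&q+1\end{pmatrix}.$$

Let $Y=\ker\partial$. Vanishing cycles give an exact sequence
$$0\to Y^*(1)\to H\to Y\to0,$$
in which $G_{K_q}$ acts trivially on $Y$, and the monodromy is the natural injection $Y\to Y^*$ [Raj].

The group $H^1(K_q,H)$ is finite, while $H^1(K_q,Y)$ is torsion-free. So every local class comes from $Y^*(1)$, and its image in $H^1(K_q,\bar T)$ is ordinary. This supplies the missing point in Proposition 3.1.

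Let $\Phi$ be the module of Frobenius invariants in $H^1(I_q,H)$. Then
$$\Phi=Y^*/Y=E/(Y+\partial^*U)\simeq U/\partial\partial^*U.$$
Over the maximal unramified extension we have $H^2(\mathcal X,\mathcal L(1))_{\mathfrak m}=U$, and the classes supported on the special fibre form $\partial\partial^*U$. So restriction to the generic fibre embeds $U/\partial\partial^*U$ in $\Phi$. This embedding is bijective, because the two groups have the same order.

A CM point extends to a section through a smooth point. The residue of its cycle class is therefore the image of its specialization in $U$. By the $q$-adic uniformization of CM points [BD], there is a CM family on $X_{Qq}$ that specializes to the given family in the first copy of $M_Q$.

We have $T_q\equiv\pm(q+1)\pmod{\mathfrak m}$. So $(\phi,\pm\phi)$ defines a non-zero functional on $\Phi/\mathfrak m$. By [BLR], $H/\mathfrak m$ is a direct sum of copies of $\bar T$. Since $q^2\not\equiv1\pmod p$, the module $\Phi/\mathfrak m$ is the space of Frobenius invariants in $H^1(I_q,H/\mathfrak m)$, and each copy of $\bar T$ contributes one line to it. Our functional is therefore induced by a non-zero map $\xi:H/\mathfrak m\to\bar T$.

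By construction, the residue of $\kappa_\xi(m)$ at $q$ is $\lambda_\phi(m)$. An ordinary class is determined by its residue, so the proposition follows. ∎

### 5.2. A criterion

Let $Q=q_1\cdots q_n$ be odd. Start from the map $H_1\to\bar T$ attached to $f$, and apply the two propositions alternately. We obtain a non-zero functional $\phi_Q$ on $M_Q/\mathfrak m$. It does not depend on any Heegner pair.

**Corollary 5.3.** *Let $(K,\chi)$ be a Heegner pair inert at $Q$. If $\lambda_{\phi_Q}(1)\ne0$, then $\bar\kappa(K,\chi)\ne0$. The converse holds if $\mathrm{Sel}_Q(1)=0$.*

*Proof.* By Propositions 4.1(1), 5.1 and 5.2, the systems $\kappa$ and $\lambda$ along the chain are either all zero or all non-zero. This gives the first claim.

If $\mathrm{Sel}_Q(1)=0$, then by Lemma 2.3 the group $\mathrm{Sel}_{Q/q_n}(1)$ is a line that localizes injectively at $q_n$. If the systems are non-zero, Proposition 4.1(3) shows that this line is spanned by the class $\kappa_\xi(1)$ on $X_{Q/q_n}$. Now apply Proposition 5.1. ∎

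## 6. Congruent forms of Selmer rank one

In this section and the next, $(K_0,\chi)$ is a Heegner pair in which $2$ and $p$ split. We also assume that some admissible prime $q_0$ of sign $-$, with $\chi(q_0)=1$, ramifies in $K_0$. We call such a pair *auxiliary*, and write $\eta_0=\eta_{K_0}$.

### 6.1. Statement

A *Taylor–Wiles prime* will mean a prime $t\nmid Np$ with $t\equiv1\pmod{p^a}$ and $\chi(t)=\eta_0(t)=1$, at which Frobenius has eigenvalues $2$ and $1/2$ on $\bar T$. The integer $a\ge1$ is fixed below. Such primes exist because $\mathrm{SL}_2(\mathbb F_p)$ is perfect.

**Theorem 6.1.** *There is a newform $g$ of weight $k$ and trivial character, with residual representation $\bar\rho$, such that:*

1. *its level is $Nq_0$ times a product of squares of distinct Taylor–Wiles primes, and $a_{q_0}(g)=-q_0^{r-1}$;*
2. *its Hecke polynomial at $p$ has distinct roots;*
3. *$H^1_f(K_0,V_g\otimes\chi)$ is a line that localizes injectively at each prime above $p$.*

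### 6.2. First order deformations

Let $\theta\in\{\chi,\chi\eta_0\}$ and $A=\bar T\otimes\theta$. Let $\Sigma$ be the set of primes dividing $pNq_0\,\mathrm{cond}(\theta)$, and let $G_\Sigma$ be the Galois group of the maximal extension of $\mathbb Q$ unramified outside $\Sigma$ and $\infty$. We have $H^0(\mathbb Q_v,A)=0$ for all $v\in\Sigma$. Put
$$U=H^1(G_\Sigma,A),\qquad U_0=\ker\bigl(U\to H^1(\mathbb Q_p,A)\bigr)=H^1_c(G_\Sigma,A).$$
Then $U_0$ is dual to $H^2(G_\Sigma,A)$. If $n_\theta=\dim U_0$, the Euler characteristic formula gives $\dim U=n_\theta+1$. These groups do not change when Taylor–Wiles primes are added to $\Sigma$. Fix $a$ with
$$p^a>n_\chi+n_{\chi\eta_0}+2.$$

Let $P$ be a finite set of Taylor–Wiles primes. Let $R_P$ be the universal ring for deformations as in §2.3 that are special at $q_0$, unrestricted at $P$, and unramified outside $P$ and $Npq_0$. Let $\mathfrak t_P$ be its tangent space.

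The next lemma says that a generalized height pairing, in the sense of [Ne3], can be given maximal rank.

**Lemma 6.2.** *There is a set $P$ and a class $x\in\mathfrak t_P$ such that the map $x\,\cup:U\to H^2(G_{\Sigma\cup P},A)$ is surjective.*

*Proof.* For $x\in\mathfrak t_P$, $u\in U$ and $u'\in U_0$, put $B_x(u,u')=\langle x\cup u,u'\rangle$. Identify $\mathrm{Sym}^2A$ with $\mathrm{ad}^*(1)$. Then
$$B_x(u,u')=\langle x,u\cup u'\rangle,\qquad u\cup u'\in H^2_c(G_{\Sigma\cup P},\mathrm{Sym}^2A).$$

We will choose $P$ so that every tensor $\omega\in U\otimes U_0\subset U\otimes U$ killed by all the $B_x$ is symmetric. Then every alternating form on $U$ restricts to some $B_x$. Since $U_0$ is a hyperplane, there is an alternating form whose radical meets $U_0$ trivially, and the lemma follows.

*Step 1: a necessary condition.* Choose cocycles $u_0,\dots,u_n$ giving a basis of $U$, such that $u_1,\dots,u_n$ give a basis of $U_0$. Write $\omega=\sum\omega_{ij}u_i\otimes u_j$, with $\omega_{i0}=0$, and put
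$$Z=\sum\omega_{ij}\,u_i\cup u_j\in Z^2(G_\Sigma,\mathrm{Sym}^2A).$$
At $t\in P$ we have $u_j=d\beta_j$ for a unique $\beta_j\in A$. The compactly supported class of $\omega$ is represented by $Z$ together with local trivializations. The one at $t$ is the unramified cochain $w_t=-\sum\omega_{ij}u_i\cup\beta_j$.

Suppose that all the $B_x$ kill $\omega$. The space $\mathfrak t_P$ contains every class in $H^1(G_{\Sigma\cup P},\mathrm{ad})$ that is locally trivial on $\Sigma$. By Poitou–Tate duality, the class of $\omega$ then comes from $\bigoplus_{v\in\Sigma}H^1(\mathbb Q_v,\mathrm{Sym}^2A)$. So $Z=d\zeta$ for a cochain $\zeta$ on $G_{\Sigma\cup P}$ that differs from $w_t$ by a coboundary at each $t\in P$.

This $\zeta$ vanishes on the inertia groups at $P$. As $Z$ is inflated from $G_\Sigma$, so is $\zeta$. Moreover,
$$\zeta(\mathrm{Frob}_t)-w_t(\mathrm{Frob}_t)\in(\mathrm{Frob}_t-1)\,\mathrm{Sym}^2A\qquad(t\in P).\tag{6.1}$$

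*Step 2: violating the condition.* There are only finitely many pairs $(\omega,\zeta)$ in which $\omega$ is not symmetric and $\zeta$ is a cochain on $G_\Sigma$ with $d\zeta=Z$. It suffices to find, for each pair, one Taylor–Wiles prime at which (6.1) fails.

Let $L$ be the field cut out by $\bar T$, $\mu_{p^a}$, $\chi$ and $\eta_0$. Let $\sigma\in G_{\mathbb Q}$ act on $L$ as a Taylor–Wiles Frobenius. For a commutator $\tau=[\tau_1,\tau_2]$ of elements of $G_L$, we have $u_i(\tau)=0$. So replacing $\sigma$ by $\tau\sigma$ changes neither the $\beta_j$ nor the value of $w_t$. On the other hand, the equation $d\zeta=Z$ gives
$$\zeta(\tau\sigma)-\zeta(\sigma)=\zeta(\tau)=Z(\tau_2,\tau_1)-Z(\tau_1,\tau_2)=\sum_{i,j}(\omega_{ji}-\omega_{ij})\,u_i(\tau_1)\,u_j(\tau_2).$$

By Lemma 2.2, the vectors $(u_i(\tau_1))_i$ span $A^{n+1}$. Since $\omega$ is not symmetric, the values on the right span $\mathrm{Sym}^2A$. The coinvariants of $\sigma$ on $\mathrm{Sym}^2A$ are non-zero. Hence (6.1) fails when the Frobenius is $\sigma$, or when it is some $\tau\sigma$. Chebotarev's theorem provides the prime. ∎

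### 6.3. Proof of Theorem 6.1

Choose $P$ so that Lemma 6.2 holds for both values of $\theta$. By Lemma 2.2 we can enlarge $P$ so that no non-zero class in $H^1(\mathbb Q,\mathrm{ad}(1))$ unramified outside $Npq_0$ is locally trivial on $P$. The dual Selmer group then vanishes, even when no condition is imposed on it at $p$.

By the usual duality calculations ([DDT], [CHT, §2]), this has three consequences. We have $\dim\mathfrak t_P=|P|$. The space $\mathfrak t_P$ surjects onto the local tangent space at $p$. Finally, $R_P$ is a quotient of $\mathcal O[[x_1,\dots,x_{|P|}]]$ by at most $|P|$ relations.

Modulo $\varpi$, the local lifting ring at $t\in P$ is a power series ring divided by a single relation $\delta^{p^{a'}}$, where $\delta$ is one of the variables and $a'\ge a$. So there is no obstruction to lifting over $\mathbb F$-algebras whose maximal ideal has trivial $p^a$-th power. We obtain a homomorphism
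$$R_P\longrightarrow\mathbb F[x_1,\dots,x_{|P|}]/(x_1,\dots,x_{|P|})^{p^a}\tag{6.2}$$
that is bijective on tangent spaces.

For each $\theta$, consider the $\theta$-twist of the universal deformation. Its cohomology over $G_{\Sigma\cup P}$ is computed by a minimal complex $R_P^{n_\theta+1}\to R_P^{n_\theta}$, placed in degrees one and two. The derivative of the differential in the direction $x$ is $\pm x\,\cup$. By Lemma 6.2, some maximal minor $\Delta_\theta$ has a non-zero leading form of degree $n_\theta$ under (6.2).

Let $\mathbf a\in R_P$ be the trace of crystalline Frobenius, normalized to specialize to $a_p$. It is a unit if $f$ is ordinary. Otherwise it is a coordinate on the Fontaine–Laffaille deformation ring, and so has a non-zero linear term under (6.2). By the choice of $a$, the element
$$\Delta_\chi\,\Delta_{\chi\eta_0}\,(\mathbf a^2-4p^{k-1})$$
has non-zero image under (6.2).

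By the theorem $R=\mathbb T$ of [DFG, §3], the deformation ring with no condition at $q_0$ is finite, flat and reduced, and its points come from newforms of weight $k$ and level prime to $p$. Its quotient $R_P$ is thus finite over $\mathcal O$, with reduced generic fibre. It is also flat, by the count of relations. So our element is non-zero at the point of some newform $g$.

This form satisfies (2). It satisfies (1) by Lemma 2.1 and local-global compatibility.

Since $\Delta_\theta(g)\ne0$, we have $H^2(G_{\Sigma\cup P},V_g\otimes\theta)=0$. By duality, $H^1(G_{\Sigma\cup P},V_g\otimes\theta)$ is a line that localizes injectively at $p$. So each eigenspace of $H^1_f(K_0,V_g\otimes\chi)$ has dimension at most one.

The residual Selmer groups of $g\otimes\chi$ and $f\otimes\chi$ over $K_0$ coincide, because the local cohomology at $q_0$ and at $P$ vanishes. By (2.1) and Flach's pairing, $\dim H^1_f(K_0,V_g\otimes\chi)$ is odd. This proves (3). ∎

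## 7. Kolyvagin's conjecture for auxiliary pairs

We now combine Theorem 6.1 with Iwasawa theory.

### 7.1. Results on $p$-adic $L$-functions

Let $h$ be a newform of weight $k$, trivial character and level $M\ge5$ prime to $p$. Assume that its Hecke polynomial at $p$ has distinct roots, and that its residual representation is absolutely irreducible over $K_0$. Assume also that $q_0\,\|\,M$ with $a_{q_0}(h)=-q_0^{r-1}$, and that all other primes dividing $M$ split in $K_0$. Then $X_0(M)$ has Heegner points over $K_0$. Let $y\in H^1_f(K_0,T_h)$ be the basic Heegner class, where $T_h$ is the quotient lattice of the cohomology.

Let $\Lambda=\mathcal O^{\mathrm{ur}}[[X,Y]]$ be the Iwasawa algebra of the $\mathbb Z_p^2$-extension of $K_0$. Here $X$ and $Y$ correspond to the $+$ and $-$ eigenspaces of the Galois group, so that $X=0$ is the anticyclotomic line.

Let $\mathfrak X$ be the dual of Greenberg's Selmer group of $W_h$ over this extension, with scalars extended to $\Lambda$. This Selmer group has no condition at one prime above $p$ and the trivial condition at the other. Let $\mathscr L^{\mathrm{Gr}}(X,Y)$ be the corresponding Rankin–Selberg $p$-adic $L$-function. Let $\mathscr L(Y)\in\mathcal O^{\mathrm{ur}}[[Y]]$ be the $p$-adic $L$-function of [BDP1], that is, the square of the measure obtained by evaluating $h$ at CM points [CH]. By their interpolation formulas, $\mathscr L^{\mathrm{Gr}}(0,Y)$ and $\mathscr L(Y)$ generate the same ideal after inverting $p$.

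**Theorem 7.1.** *In this setting the following hold.*

1. (Fouquet–Wan [FW, Theorems 4.41 and 7.32].) *For every height one prime $\mathfrak P$ of $\Lambda$ that is not extended from $\mathcal O^{\mathrm{ur}}[[X]]$,*
$$\operatorname{ord}_{\mathfrak P}\mathscr L^{\mathrm{Gr}}\le\operatorname{length}\mathfrak X_{\mathfrak P}.$$
2. (Hsieh [Hs, Theorem B].) *The series $\mathscr L$ is non-zero modulo $\varpi$.*
3. (Bertolini–Darmon–Prasanna [BDP1, Theorem 5.13], [BDP2, §4.1].) *Let $\omega_h$ be the de Rham class of $h$, and $\log$ the Bloch–Kato logarithm at a prime above $p$. Up to a unit,*
$$\mathscr L(0)=\bigl(1-p^{-r}a_p(h)+p^{-1}\bigr)^2\,\langle\log y,\omega_h\rangle^2.$$

The constants omitted in (3) are units because $p>k$ and $p$ is unramified in $K_0$. Parts (1) and (2) are combined in a similar way in [Cas].

### 7.2. Non-vanishing

**Theorem 7.2.** *For every auxiliary pair $(K_0,\chi)$ we have $\bar\kappa(K_0,\chi)\ne0$.*

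*Proof.* Take $g$ as in Theorem 6.1, and put $h=g\otimes\chi$. Then $h$ satisfies the assumptions of §7.1. Its residual representation has no invariants over $K_{0,v}$ for any $v\mid Mp$.

Define $\mu$ and $b$ for $h$ as in §4.2. For $v\mid p$, let $\delta$ be the length of the cokernel of
$$H^1_f(K_0,T_h)\longrightarrow H^1_f(K_{0,v},T_h)\simeq\mathcal O.$$
It is finite by Theorem 6.1, and complex conjugation shows that it is the same for both primes $v,\bar v$ above $p$.

*Step 1: we have $\operatorname{ord}_\varpi\mathscr L(0)\le b+2\delta$.* The local and global invariants vanish. So Greenberg's Selmer complex is represented by a square matrix over $\Lambda$, with cokernel $\mathfrak X$, and its formation commutes with specialization. Let $d(X,Y)$ be the determinant of this matrix.

By Theorem 7.1(1), $\mathscr L^{\mathrm{Gr}}$ divides $e(X)\,d(X,Y)$ for some $e(X)\ne0$. Since $\mathscr L\ne0$, we may suppose $e(0)\ne0$. Setting $X=0$ and using Theorem 7.1(2), we find that $\mathscr L(Y)$ divides $d(0,Y)$.

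Now $\operatorname{ord}_\varpi d(0,0)$ is the length of Greenberg's Selmer group of $W_h$ over $K_0$. We compute this length as in [JSW, §3.2]. The subgroup of $H^1_f(K_0,W_h)$ of classes trivial at $v$ has length $b+\delta$. Relaxing the condition at $v$ does not enlarge $H^1_f(K_0,T_h)$. So, by duality, removing the condition at $\bar v$ from our subgroup adds a further $\delta$.

*Step 2: we have $\operatorname{ord}_\varpi\mathscr L(0)\ge2\mu+2\delta$.* Let $\mathcal D$ be the strongly divisible lattice attached to $T_h$. By [BK, Lemma 4.5],
$$H^1_f(\mathbb Q_p,T_h)=\mathcal D/(1-\varphi)\mathrm{Fil}^0\mathcal D,$$
and the class of $z\in\mathcal D$ has logarithm $(1-\varphi)^{-1}z$.

The form $h$ has integral $q$-expansion. By the integral comparison theorem ([FJ], [DFG, §1]), $\omega_h$ therefore lies in $\mathrm{Fil}^0$ of the dual lattice. The Euler factor in Theorem 7.1(3) is $\det(1-\varphi)$. Since the pairing is alternating on a plane,
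$$\det(1-\varphi)\,\langle(1-\varphi)^{-1}z,\omega_h\rangle=\langle z,(1-\varphi)\omega_h\rangle\in\mathcal O.$$
As $y_v$ is divisible by $\varpi^{\mu+\delta}$, the claim follows.

The two steps give $2\mu\le b$. By Proposition 4.2 and Remark 4.3, some Kolyvagin class of $h$ over $K_0$ is non-zero modulo $\varpi$.

*Step 3: descent to $f$.* Modulo $\varpi$, the $q$-expansion of $h$ is obtained from that of $f$ in three moves. We stabilize at $q_0$, remove the Euler factors at the Taylor–Wiles primes dividing $M$, and twist by $\chi$. The coefficients at the primes dividing $Np$ agree because they are determined by $\bar\rho$.

These moves are given by a correspondence $\mathcal C$ from level $N$ to level $M$. Up to a unit, it is built from degeneracy maps and the operator
$$\sum_{u\bmod c}\chi(u)\begin{pmatrix}1&u/c\\0&1\end{pmatrix}.$$

By [FJ, Theorem 2.1], the eigenspaces of $f$ and of $h$ for the full Hecke algebras, in cohomology modulo $\varpi$, have dimension two. The correspondence $\mathcal C$ maps the first to the second. This map is non-zero by the comparison theorem, since it is non-zero on $q$-expansions. By irreducibility it is an isomorphism. Dually, the projection of the cohomology of level $M$ onto $T_h/\varpi$ is, up to a unit, the transpose $\mathcal C^t$ followed by the projection onto $\bar T$.

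Apply $\mathcal C^t$ to a Heegner cycle of conductor $m$. The degeneracy maps act through isogenies given by invertible ideals, and so produce Galois conjugates. The twisting operator produces a conjugate of
$$\sum_{s\in\mathrm{Gal}(K_0[cm]/K_0[m])}\chi(s)\,s\,z_{cm},$$
because the primes dividing $c$ split in $K_0$. Galois conjugation changes a derived class at most by a sign. Hence each Kolyvagin class of $h$ modulo $\varpi$ is a scalar multiple of the corresponding class of $\bar\kappa(K_0,\chi)$. The theorem follows. ∎

## 8. Proof of the main results

Let $K$ be as in Theorem 1.2, and write $\eta=\eta_K$. Choose an admissible prime $q_0$ of sign $-$ that is odd and splits in $K$. Then choose an imaginary quadratic field $K_0$, of discriminant $-D_0<-4$, that is ramified at $q_0$ and split at all primes dividing $2pND$. Both $(K_0,1)$ and $(K_0,\eta)$ are auxiliary pairs.

By ramification, $K$ and $KK_0$ are linearly disjoint from $\mathbb Q(\bar T)$. This justifies the choice of $q_0$, and the choices of primes below.

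### 8.1. A rigid level

For a product $Q$ of admissible primes, let $S_Q(\mathrm{ad})$ be the tangent space of the deformations in §2.3 that are special at $Q$ and unramified outside $NpQ$. Let $S_Q(\mathrm{ad}(1))$ be its dual Selmer group. By Wiles's formula they have the same dimension. The idea of killing these groups with special primes is due to Khare and Ramakrishna [KR].

**Lemma 8.1.** *There is an odd $Q$, whose prime factors are inert in both $K$ and $K_0$, such that $S_Q(\mathrm{ad})=0$ and $S_Q(\theta)=0$ for all $\theta\in\{1,\eta\eta_0,\eta,\eta_0\}$.*

*Proof.* Given $Q$, consider the four groups $S_Q(\theta)$ and the two adjoint groups. We claim that we can find a further admissible prime $q$, of either sign and inert in both fields, with prescribed localization behaviour. That is, for each non-zero group whose local cohomology at $q$ is non-zero, we may decide independently whether the group localizes trivially.

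Take $\sigma\in G_{\mathbb Q}$ that acts as $\pm\mathrm{diag}(1,4)$ on $\bar T$ and non-trivially on $K$ and $K_0$. After raising $\sigma$ to a power of $p$, all our classes vanish on the subgroup it generates. By Lemma 2.2 we can then multiply $\sigma$ by an element of $G_L$ so that exactly the chosen groups restrict non-trivially. Chebotarev's theorem gives the claim.

By Lemma 2.3, a prime of sign $+$ affects the pair $\theta=1,\eta\eta_0$, and a prime of sign $-$ affects the pair $\theta=\eta,\eta_0$. By (2.1) the two dimensions in each pair have the same parity, and this persists as primes are added. If we make every non-zero group in a pair localize non-trivially, the larger of the two dimensions drops. So we can arrange that all four groups $S_Q(\theta)$ vanish.

Suppose that $S_Q(\mathrm{ad})\ne0$. If $S_Q(\mathrm{ad}(1))$ localizes non-trivially at $q$, then by duality relaxing the condition at $q$ does not enlarge $S_Q(\mathrm{ad})$. In that case $S_{Qq}(\mathrm{ad})$ is the kernel of localization on $S_Q(\mathrm{ad})$.

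We add two such primes, both of sign $+$. At the first, let $S_Q(\mathrm{ad})$ localize trivially. It is then unchanged, while the groups for $\theta=1,\eta\eta_0$ become lines. At the second, let the adjoint group and both lines localize non-trivially. The four groups vanish again, and the adjoint group has become smaller. Repeating this, we kill it.

Finally, $\dim S_1(1)+\dim S_1(\eta)$ is odd by (2.1), and each prime changes this sum by one. So $Q$ is odd. ∎

### 8.2. Comparison of toric periods

*Proof of Theorem 1.2.* Take $Q$ as in Lemma 8.1. The module $M_Q$ is non-zero, since it carries the functional $\phi_Q$. Every eigenform in it gives a deformation that is special at $Q$. Since $S_Q(\mathrm{ad})=0$, the corresponding deformation ring is a quotient of $\mathcal O$. So there is just one such newform $g$, and by Lemma 2.1 its conductor is $NQ$.

Hence $M_Q$ is free of rank one. Fix an isomorphism $\phi:M_Q\to\mathcal O$ that reduces to $\phi_Q$.

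Let $K'\in\{K,K_0\}$ have discriminant $-D'$. Let $\chi$ be trivial or the character of the other field, and let $c$ be its conductor. Put
$$\mathscr P(K',\chi)=\phi\Bigl(\sum_{s\in\mathrm{Gal}(K'[c]/K')}\chi(s)\,s\,z_c\Bigr)\in\mathcal O.$$
This makes sense whether or not the primes dividing $c$ split in $K'$. Since $\phi$ is an Atkin–Lehner eigenvector, the period is independent of the CM family up to sign.

Waldspurger's formula, in the explicit form of [CST, Theorem 1.8], reads
$$L(g\otimes\chi,r)\,L(g\otimes\chi\eta_{K'},r)=\pm\,C\,\frac{\mathscr P(K',\chi)^2}{c\,D'^{\,r-1/2}}.$$
Here $C\ne0$ depends only on $g$ and $\phi$, and we have fixed an isomorphism $\mathbb C\simeq\bar{\mathbb Q}_p$.

The product of the four central values $L(g\otimes\theta,r)$, for $\theta\in\{1,\eta,\eta_0,\eta\eta_0\}$, can be grouped according to $K$ or according to $K_0$. Comparing the two groupings gives
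$$\mathscr P(K,1)^2\,\mathscr P(K,\eta_0)^2=\pm(D/D_0)^{2r-2}\,\mathscr P(K_0,1)^2\,\mathscr P(K_0,\eta)^2.$$

By Theorem 7.2, the systems $\bar\kappa(K_0,1)$ and $\bar\kappa(K_0,\eta)$ are non-zero. By Lemma 8.1, the group $\mathrm{Sel}_Q(1)$ vanishes for both pairs. So Corollary 5.3 shows that the right-hand side is a unit.

Both periods on the left are integral, so $\mathscr P(K,1)$ is a unit. By Corollary 5.3 again, $\bar\kappa(K,1)\ne0$. By Proposition 4.1(2), we can take a non-zero class $\kappa_1(m)$ in which the prime factors of $m$ have any prescribed depth $j$. It is the reduction of $\kappa_j(m)$. ∎

*Proof of Theorem 1.3.* If $y_K\ne0$, the corank is one by Theorem 1.1; one may also apply [How, Theorem 1.6.1] to the classes of §3.

Conversely, suppose that the corank is one. Theorem 1.2 and Proposition 4.2 give $2\mu=b$. In particular $\mu$ is finite, so $y_K\ne0$. Algebraic cycles then account for the whole divisible part of $H^1_f(K,W)$, so $b$ is the length of $\text{Ш}(K,W)$. ∎
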